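\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Onsager's Limiting Law for the Conductivity of Brownian Electrolytes in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian ions in three dimensions with Coulomb and hydrodynamic interactions, both regularized at a fixed ionic radius. We prove that at low concentration their conductivity obeys the Debye--H\"uckel--Onsager square root law, with the predicted relaxation and electrophoretic coefficients. Valences and mobilities may be unequal, and the infinite volume limit may be taken first. The proof localizes the relative entropy method of Jabin and Wang, so that its constants do not depend on the volume. It uses no closure assumption, cluster expansion or spectral gap.
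\end{abstract}

\tableofcontents

\section{Introduction}
Consider finitely many species of ions $a$, with valences $z_a\neq0$ and diffusion coefficients $D_a$, in a solvent of viscosity $\eta$. We take $k_BT=1$, and the unit of length is $4\pi$ times the Bjerrum length. Two ions at distance $r$ have the energy
\begin{equation}\label{micro}
z_az_b\,\frac{1-e^{-r/\alpha}}{4\pi r}+w_{ab}(r).
\end{equation}
The first term is the Kramers--Hellmann potential with ionic radius $\alpha>0$. The repulsions $w_{ab}=w_{ba}\ge0$ are Lipschitz with compact support. We assume that they all vanish identically, or that $w_{ab}(0)>0$ for all $a,b$. We also assume $D_a>1/(6\pi\eta\alpha)$, which says that the Stokes radii are smaller than $\alpha$.

All these parameters are fixed, and {\em only the concentration tends to zero}. Species $a$ has activity $\zeta_a\eps^2$, where $\eps\to0$ and
\begin{equation}\label{neutral}
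\zeta_a>0,\qquad \sum_a\zeta_az_a=0,\qquad \sum_a\zeta_az_a^2=1 .
\end{equation}
The Debye length is then $1/\eps$, and from now on we take it as the unit of length. The ions move in a cubic torus $\Lambda$ of side $L$. With $m=1/(\alpha\eps)$, the periodic potential $v$ is defined by
\begin{equation}\label{defv}
\cL v=\eps\delta_0,\qquad \cL f=-\Delta f+m^{-2}\Delta^2f+L^{-2}\bar f,
\end{equation}
where $\bar f$ is the average of $f$. The last term only fixes the additive constant in $v$ and produces no force. Up to that constant, $v/\eps$ is the difference of the periodic Coulomb potential and the periodic Yukawa potential of mass $m$. In particular
\begin{equation}\label{vbound}
v(x)=\eps\,\frac{1-e^{-m|x|}}{4\pi|x|}+O(\eps/L),\qquad |v(x)|\le\frac{C\eps}{|x|+\eps}.
\end{equation}
The Oseen tensor is regularized in the same way:
\[
\hat S(k)=\eta^{-1}\hat v(k)\,\Pi(k),\qquad \Pi(k)=\mathrm{Id}-\frac{k\otimes k}{|k|^2},\qquad \Pi(0)=0.
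\]
For $N$ ions of species $a_i$ at positions $x_i$, the energy and the mobility matrix are
\begin{gather*}
H=\sum_{i<j}\Big(z_iz_jv(x_i-x_j)+w_{a_ia_j}(|x_i-x_j|/\eps)\Big),\\
M=D+S^\circ,\qquad D_{ij}=D_{a_i}\delta_{ij},\qquad S^\circ_{ij}=S(x_i-x_j)\mathbf 1_{i\ne j}.
\end{gather*}
By cubic symmetry $S(0)$ is a scalar, equal to $1/(6\pi\eta\alpha)+O(\eps/L)$. Hence, for some $d_0>0$ and $\eps$ small,
\begin{equation}\label{Mlower}
M\ge d_0+\big(S(x_i-x_j)\big)_{i,j}\ge d_0 .
\end{equation}
Since $M$ is divergence free, the Brownian dynamics of the ions is
\begin{equation}\label{SDE}
\ud \mathbf x=-M\nabla H\ud t+\sqrt{2M}\ud B_t .
\end{equation}
It is reversible for the grand canonical measure $\nu=Z^{-1}e^{-H}\,\mathsf P$. Here $\mathsf P$ is the ideal gas, in which the species are independent Poisson processes of intensities $\zeta_a/\eps$.

A Debye volume contains about $1/\eps$ ions, coupled with strength $\eps$, so the system is locally of mean field type. But the number $L^3$ of such volumes is arbitrary, and the effect that we want to compute is the first correction to the mean field.

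\medskip
{\bf Notations}: We write $z_i=z_{a_i}$, $e=(1,0,0)$ and $Y(x)=e^{-|x|}/(4\pi|x|)$. On $\Lambda$, $|x|$ is the distance to the origin. The symbol $\E$ is the expectation under $\nu$, and $n_a$ is the mean density of species $a$. The electric potential is
\[
U(x)=\sum_jz_jv(x-x_j).
\]
An exponent $(i)$ or $(ij)$ means that these ions have been removed. A {\em field} is a family $X=(X_i)$ of vectors of $\R^3$ depending on the configuration. We set
\[
\la X,X'\ra=\frac1{|\Lambda|}\,\E\sum_iX_i\cdot X_i',\qquad \|X\|^2=\la X,X\ra,\qquad \bz=(z_ie)_i .
\]
Constants never depend on $\eps$ or $L$. All limits are taken as $\eps\to0$ and $L\to\infty$, {\em with no relation between the two}.

\subsection{Which conductivity: The variational formula}
By the Einstein relation, the conductivity in a weak constant field is the diffusion coefficient of the dipole moment $P_t=\sum_iz_i\,e\cdot x_i(t)$ per unit volume, the trajectories being lifted to $\R^3$. In the units of \eqref{micro} it is
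\[
\sigma=\frac{\eps^3}{|\Lambda|}\,\E\lim_{t\to\infty}\frac{\E\big[(P_t-P_0)^2\,\big|\,N,a_1,\dots,a_N\big]}{2t}.
\]
For a given list of ions, \eqref{SDE} is a uniformly elliptic reversible diffusion with periodic coefficients. The classical formula for its effective diffusivity \cite{BLP,Spohn} gives
\begin{equation}\label{sigma}
\sigma=\eps^3\inf_\phi\,\la \bz+\nabla\phi,\ M(\bz+\nabla\phi)\ra ,
\end{equation}
where $\phi$ is, for each list of ions, a Lipschitz function on $\Lambda^N$. We use the dynamics only through \eqref{sigma}. Independent ions with the same concentrations $c_a=\eps^3n_a$ would have the Nernst--Einstein conductivity
\[
\sigma^0=\sum_ac_az_a^2D_a=\eps^3\la\bz,D\bz\ra .
\]

Call a field $J$ {\em solenoidal} if $\sum_i\dv_{x_i}(e^{-H}J_i)=0$. Such a field is orthogonal to every gradient. This gives a two-sided bound, of the type introduced in \cite{PS}.

\begin{Prop}\label{hyper}
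For any $F=\bz+\nabla\phi$ and any solenoidal $J$,
\[
\la F,MF\ra-\big\la MF-J,\ M^{-1}(MF-J)\big\ra\ \le\ \eps^{-3}\sigma\ \le\ \la F,MF\ra .
\]
\end{Prop}
\begin{proof}
If $F'=\bz+\nabla\phi'$, then $F'-F$ is a gradient, so
\[
\la F',MF'\ra=\la F,MF\ra+2\la F'-F,MF-J\ra+\la F'-F,M(F'-F)\ra .
\]
It remains to complete the square.
\end{proof}

\subsection{The limit problem. Onsager's coefficient}
In the Debye--H\"uckel theory, the fluctuations of the ionic densities have the covariance
\[
\sC_{ab}(k)=\zeta_a\delta_{ab}-\frac{\zeta_az_a\,\zeta_bz_b}{1+|k|^2},\qquad\text{with}\qquad \sC^{-1}_{ab}(k)=\frac{\delta_{ab}}{\zeta_a}+\frac{z_az_b}{|k|^2}.
\]
Let $\cH$ be the real Hilbert space of kernels $g=(g_{ab})$, $g_{ab}:\R^3\to\R^3$, with the scalar product
\[
(g,g')=\sum_{a,b,c}\zeta_a\int\overline{\hat g_{ab}}\cdot\hat g'_{ac}\ \sC_{bc}\,\frac{\ud k}{(2\pi)^3}.
\]
The space $\cD$ of $C_c^\infty$ kernels such that every $g_{ab}$ has integral zero is dense in $L^2$, hence in $\cH$. We write $(Dg)_{ab}=D_ag_{ab}$.

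A {\em pair function} is a family $\varphi_{ab}\in C_c^\infty(\R^3)$ with $\varphi_{ab}(x)=\varphi_{ba}(-x)$. Let $\cG\subset\cH$ be the closure of the gradients of pair functions. The relaxation coefficient is
\begin{equation}\label{defR}
\cR=\max_{g\in\cG}\big\{2(D\mathsf f,g)-(Dg,g)\big\},\qquad \hat{\mathsf f}_{ab}(k)=\frac{z_a^2z_b}{|k|^2}\,e .
\end{equation}
The maximizer describes the distortion of the ionic atmosphere.

We say that $\gamma\in\cD$ is {\em admissible} if $(\dv\gamma_{ab})(x)+(\dv\gamma_{ba})(-x)=0$. We then define $g^\gamma\in\cH$ by $\hat g^\gamma_{ab}=\sum_c\sC^{-1}_{bc}\zeta_c\hat\gamma_{ac}$, so that
\begin{equation}\label{dualg}
(g^\gamma,g)=\sum_{a,b}\zeta_a\zeta_b\int\gamma_{ab}\cdot g_{ab}.
\end{equation}

\begin{Prop}\label{limit}
Every element of $\cG^\perp$ is a limit of kernels $g^\gamma$ with $\gamma$ admissible. Moreover
\begin{equation}\label{Rformula}
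\cR=\frac13\int\max_{A}\Big\{2\sum_{a,b}\zeta_a\zeta_bD_az_a^2z_bA_{ab}-\sum_a\zeta_aD_a(A\sC(k)A^T)_{aa}\Big\}\frac{\ud k}{(2\pi)^3(1+|k|^2)^2},
\end{equation}
the maximum being over real antisymmetric matrices. For two species,
\begin{equation}\label{binary}
\cR=\frac{|z_1z_2|}{12\pi}\,\frac{q^*}{1+\sqrt{q^*}}\ \sum_a\zeta_az_a^2D_a,\qquad q^*=\frac{\sum_a\zeta_az_a^2D_a}{D_1+D_2}.
\end{equation}
\end{Prop}
This Fourier computation is carried out in the appendix.

\subsection{Main result}
\begin{theorem}[Onsager's limiting law]\label{main}
As $\eps\to0$ and $L\to\infty$ in any way, $c_a/\eps^2\to\zeta_a$ and
\begin{equation}\label{law}
\sigma=\sum_ac_az_a^2D_a-\Big(\cR+\frac1{6\pi\eta}\Big)\eps^3+o(\eps^3).
\end{equation}
\end{theorem}

Let us comment on this statement.
\begin{itemize}
\item It holds in the {\em thermodynamic limit}. Since $\eps$ and $L$ are unrelated,
\[
\lim_{\eps\to0}\ \limsup_{L\to\infty}\ \Big|\frac{\sigma^0-\sigma}{\eps^3}-\cR-\frac1{6\pi\eta}\Big|=0 .
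\]
The limit of large time has already been taken in the definition of $\sigma$.

\item The concentration $c$ is of order $\eps^2$, so \eqref{law} is Kohlrausch's law: the molar conductivity decreases linearly in $\sqrt c$. For a binary salt, let $\kappa_D=(\sum_ac_az_a^2)^{1/2}$ be the inverse Debye length and $\ell_B=1/(4\pi)$ the Bjerrum length. Then
\[
\sigma=\sigma^0\Big(1-\frac{|z_1z_2|\,\ell_B\kappa_D}{3}\,\frac{q^*}{1+\sqrt{q^*}}\Big)-\frac{\kappa_D^3}{6\pi\eta}+o(\kappa_D^3),
\]
which is Onsager's formula.

\item No charge symmetry is required, and mixtures are allowed. There is no condition of high temperature either: $\alpha$ may be small compared with $\ell_B$. The coefficient depends neither on $\alpha$ nor on $w_{ab}$.

\item The ions are soft. The repulsion may be arbitrarily high, but hard cores are not covered. The solvent is described by the regularized Oseen tensor, not by boundary conditions on the ions. We give no rate for the remainder.
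\end{itemize}

The square root law was found experimentally by Kohlrausch. Debye and H\"uckel \cite{DH} explained it through the ionic atmosphere. Onsager \cite{Ons} obtained the correct coefficient by including the Brownian motion of the central ion, and mixtures were treated in \cite{OF}. These derivations truncate the hierarchy of correlations. The more recent ones \cite{DD,PNBDG} linearize the equations of fluctuating hydrodynamics. To our knowledge, the law has not previously been proved for any many-particle dynamics.

The rigorous theory of dilute electrolytes concerns equilibrium. Debye screening was proved by cluster expansions in \cite{BF,Imb}. For charge symmetric systems, the sine-Gordon measure is positive and yields correlation inequalities \cite{FP}, and the static Debye--H\"uckel theory was justified in \cite{Ken}. These are the closest results to ours. They do not treat transport coefficients.

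Our starting point is the method of Jabin and Wang \cite{JW}; see also \cite{JW2}. It rests on the fact that a normalized sum over pairs, whose kernel has mean zero in each variable, has exponential moments bounded independently of the number of particles. By the entropy inequality, such a sum is then controlled by the relative entropy under any other law. For Coulomb interactions, estimates of this family are surveyed in \cite{Ros}, and uniform bounds on partition functions are used in \cite{FW}. In those mean field problems the system has a fixed size in Debye units. Applied to the whole of $\Lambda$, a bound on the partition function would lose a factor $e^{CL^3}$.

We add two ingredients. First, we apply the exponential estimate in every ball smaller than the Debye length, and sum the results against an integrable weight. Screening pays for the localization error. Second, we construct exactly solenoidal fields which almost attain the lower bound of Proposition \ref{hyper}. This replaces all information on the relaxation of \eqref{SDE}.

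\subsection{From the potential estimate to Theorem \ref{main}}
The main estimate says that the electric potential is small, in every volume.

\begin{theorem}\label{pot}
For every $p\ge0$ there is $C_p$ such that, for $\eps$ small and $L$ large,
\[
\E\,U(0)^2\le C_0\,\eps,\qquad \E\big[U(0)^4e^{p|U(0)|}\big]\le C_p\,\eps^{9/8}.
\]
\end{theorem}

It is proved in Section \ref{sec:main}. It allows us to compute scalar products of fields in $\cH$. For $g\in\cD$ define
\[
X[g]_i=\eps\sum_{j\ne i}g_{a_ia_j}(x_i-x_j).
\]
We say that a field $X$, depending on $\eps$ and $L$, {\em has the symbol} $g\in\cH$ if there are $g^n\in\cD$ with
\[
g^n\to g,\qquad \lim_{n\to\infty}\ \limsup_{\eps,L}\|X-X[g^n]\|=0 .
\]
This notion is linear, and $DX$ then has the symbol $Dg$. The solenoidal fields are
\begin{equation}\label{fluxes}
J^0_i=D_{a_i}z_i\,e\,\exp\big(H-H^{(i)}\big),\qquad J[\gamma]_i=\eps\sum_{j\neq i}\gamma_{a_ia_j}(x_i-x_j)\exp\big(H-H^{(ij)}\big),
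\end{equation}
with $\gamma$ admissible. Indeed $e^{-H}J_i^0$ does not depend on $x_i$, and in the divergence of $e^{-H}J[\gamma]$ the terms $(i,j)$ and $(j,i)$ cancel.

\begin{Prop}\label{fields}
\begin{itemize}
\item[i)] If $X$ and $X'$ have the symbols $g$ and $g'$, then $\la X,X'\ra\to(g,g')$.
\item[ii)] $J[\gamma]$ has the symbol $g^\gamma$, and $J^0-D\bz$ has the symbol $D\mathsf f$.
\item[iii)] $S^\circ\bz$ has a symbol $\mathsf s\in\cG^\perp$, and $\la\bz,S^\circ\bz\ra\to-1/(6\pi\eta)$.
\item[iv)] If $X=X[\nabla\varphi]$ for a pair function $\varphi$, then $\la X,S^\circ X\ra\to0$ and $\la S^\circ X,M^{-1}S^\circ X\ra\to0$.
\end{itemize}
\end{Prop}
This is deduced from Theorem \ref{pot} in Section \ref{sec:fields}, together with $\eps n_a\to\zeta_a$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $g^*$ be the maximizer in \eqref{defR}. It satisfies $D(g^*-\mathsf f)\in\cG^\perp$. Given $\tau>0$, Proposition \ref{limit} provides a pair function $\varphi$ and an admissible $\gamma$ such that
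\begin{equation}\label{choice}
|\nabla\varphi-g^*|_\cH+|D(\nabla\varphi-\mathsf f)+\mathsf s-g^\gamma|_\cH\le\tau .
\end{equation}
The field $X=X[\nabla\varphi]$ is the gradient of $\frac\eps2\sum_{i\ne j}\varphi_{a_ia_j}(x_i-x_j)$. In particular $\la J^0,X\ra=0$. For $F=\bz+X$ we therefore have
\[
\begin{split}
\la F,MF\ra-\la\bz,D\bz\ra={}&\la\bz,S^\circ\bz\ra-2\la J^0-D\bz,X\ra+\la DX,X\ra\\
&+2\la S^\circ\bz,X\ra+\la X,S^\circ X\ra .
\end{split}
\]
By Proposition \ref{fields} this converges to
\[
-\frac1{6\pi\eta}-2(D\mathsf f,\nabla\varphi)+(D\nabla\varphi,\nabla\varphi)=-\frac1{6\pi\eta}-\cR+O(\tau^2).
\]
Now take $J=J^0+J[\gamma]$, so that
\[
MF-J=\Big(DX-(J^0-D\bz)+S^\circ\bz-J[\gamma]\Big)+S^\circ X .
\]
The symbol of the bracket has norm at most $\tau$ by \eqref{choice}. Using \eqref{Mlower} and iv),
\[
\limsup\,\la MF-J,M^{-1}(MF-J)\ra\le\tau^2/d_0 .
\]
We apply Proposition \ref{hyper} and let $\tau\to0$.
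\end{proof}

Until the appendix we take $w_{ab}=0$. The additional terms caused by a repulsion are estimated in subsection \ref{sec:core}.

\subsection{The scaling of the pair sums}
Let $Q$ have a positive density with respect to $\mathsf P$. Suppose that adding an ion of species $a$ at $x$ multiplies this density by $e^{h_a(x)}$; for $Q=\nu$ one has $h_a=-z_aU$. The definition of a Poisson process gives the insertion formula of Georgii, Nguyen and Zessin \cite{NZ},
\begin{equation}\label{GNZ}
\E_Q\sum_jf(a_j,x_j;\omega^{(j)})=\sum_a\frac{\zeta_a}\eps\int_\Lambda\E_Q\big[e^{h_a(x)}f(a,x;\omega)\big]\ud x,
\end{equation}
where $\omega$ denotes the configuration. It can be iterated.

Under $\mathsf P$, formula \eqref{GNZ} and neutrality \eqref{neutral} give the cancellation rule of \cite{JW}: in a product of sums $\sum_jz_jf(x_j)$, the terms in which some ion occurs exactly once have total expectation zero. We need the following one-sided version of their exponential estimate.

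\begin{lemma}\label{expLLN}
Let $B$ be a ball of diameter $t\le1$, let $|f|\le1$, and set $n=t^3/\eps$ and
\[
R=\sum_{i\ne j,\ x_i,x_j\in B}z_iz_jf(x_i)f(x_j).
\]
If $0<\lambda\le K$ and $\lambda n\le K$, then $\log\E_{\mathsf P}\,e^{-\lambda R}\le C_K\lambda^2n^2$.
\end{lemma}
\begin{proof}
Adding the diagonal to $R$ gives a square. Hence $R\ge-CN_B$, where $N_B$ is the number of ions in $B$, and
\[
e^{-\lambda R}\le1-\lambda R+\lambda^2R^2e^{C\lambda N_B}.
\]
The cancellation rule gives $\E_{\mathsf P}R=0$. The measure $e^{C\lambda N_B}\mathsf P$ has mass at most $\exp(C'n(e^{C\lambda}-1))\le C_K$. Once normalized, it is an ideal gas whose intensities in $B$ are all multiplied by $e^{C\lambda}$. This gas is still neutral, so only the terms of $R^2$ in which the two pairs coincide contribute. Their sum is at most $C_Kn^2$.
\end{proof}

To use Lemma \ref{expLLN} under $Q$, we need the relative entropy $\mathrm{Ent}(Q_B|\mathsf P_B)$ of the restrictions to $B$. Put
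\[
\Psi=\sum_a\zeta_a\,h_a(e^{h_a}-1)\ge0 .
\]
\begin{lemma}\label{locent}
$\mathrm{Ent}(Q_B|\mathsf P_B)\le\eps^{-1}\int_B\E_Q\Psi(x)\ud x$.
\end{lemma}
\begin{proof}
Wu's inequality \cite{Wu} concerns a Poisson process of intensity $\pi$ and a positive probability density $F$. If $F_\xi$ is the value of $F$ after adding the point $\xi$, it states that
\[
\E[F\log F]\le\int\E\big[F_\xi\log(F_\xi/F)-F_\xi+F\big]\,\pi(\mathrm d\xi).
\]
Apply it to the law of the ions in $B$ conditioned on those outside. Then $F_\xi=Fe^h$, and $he^h-e^h+1\le h(e^h-1)$. Average over the conditioning, using the convexity of the entropy.
\end{proof}

\section{Main Estimates: Proof of Theorem \ref{pot}}\label{sec:main}
We place an external charge near the origin and bound the free energy that the gas can gain from it.

\begin{Prop}\label{tilt}
Let $\mu=p\,\delta_0+\eps^{-1/2}\kappa$, where $|p|\le p_0$ and $\kappa$ is supported in $\{|x|\le1\}$ with $\|\kappa\|_{L^2}\le1$. For $\eps$ small and $L$ large,
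\[
\E\exp\Big(-\int U\ud\mu\Big)\le C(p_0).
\]
Moreover $\E\,U(0)^2\le C\eps$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{pot}]
Taking $\kappa=0$ gives $\E e^{p|U(x)|}\le C_p$ for all $p$ and $x$. By \eqref{GNZ}, the correlation functions of $\nu$ are
\begin{equation}\label{corr}
\varrho^{(n)}=\prod_{i\le n}\frac{\zeta_{a_i}}\eps\ \exp\Big(-\sum_{i<j}z_iz_jv(x_i-x_j)\Big)\ \E\exp\Big(-\sum_{i\le n}z_iU(x_i)\Big).
\end{equation}
H\"older's inequality then gives $\varrho^{(n)}\le C_n\eps^{-n}$.

Let $\kappa_\ell$ be a smooth radial mollifier of radius $\ell\in[\eps^{1/2},1]$. We claim that
\begin{equation}\label{meanvalue}
|v-\kappa_\ell*v|\le Cb_\ell,\qquad b_\ell(x)=\eps\,\frac{e^{-|x|/\ell}}{|x|+\eps}+\frac{\eps\ell^2}{L^3}.
\end{equation}
For $|x|\le2\ell$ this follows from \eqref{vbound}. For $|x|\ge2\ell$, use the mean value formula for the periodic Coulomb potential, whose Laplacian is $L^{-3}$, and the decay of the Yukawa potential. Thus
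\[
|U(0)|\le\Big|\int\kappa_\ell U\Big|+C\sum_jb_\ell(x_j).
\]
Since $\|\kappa_\ell\|_{L^2}=C\ell^{-3/2}$, Proposition \ref{tilt} bounds the fourth moment of the first term by $C\eps^2\ell^{-6}$. For $r=1,2,3,4$, the integrals $\eps^{-1}\int b_\ell^r$ are at most of order $\ell^2$, $\eps\ell$, $\eps^2|\log\eps|$ and $\eps^2$. Choose $\ell=\eps^{1/7}$. The bounds on $\varrho^{(n)}$ for $n\le4$ then give
\[
\E\,U(0)^4\le C\eps^{8/7}.
\]
In particular $\nu(|U(0)|>1)\le C\eps^{8/7}$. On this event we use H\"older's inequality and the exponential moments, which gives the exponent $9/8$.
\end{proof}

The proof of Proposition \ref{tilt} uses the weight
\[
\theta(x)=\frac1{1+\delta^2d(x)^2}+L^{-3/2},\qquad d(x)^2=\sum_{l=1}^3\Big(\frac L\pi\sin\frac{\pi x^l}L\Big)^2,
\]
where $\delta\in(0,1]$ will be a small constant. It satisfies
\begin{equation}\label{theta}
|\nabla^r\theta|\le\frac{C\theta}{(|x|+1/\delta)^r}\quad(r=1,2),\qquad \int_\Lambda\theta^2\le C\delta^{-3}.
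\end{equation}
It varies by a bounded factor on each unit ball, and it is of order one on $\{|x|\le2\}$. We write $\theta_j=\theta(x_j)$.

\subsection{Large scales: Localization of the energy}
\begin{lemma}\label{localize}
Let $q$ be a finite signed measure and $V=v*q$. For $L\ge L_0(\delta)$ and $\eps$ small,
\[
\int\theta^2V\ud q\ \ge\ (1-C\eps)\int\theta\ v*(\theta q)\ud q-\frac{C\delta^2}\eps\|\theta V\|_{L^2}^2,
\]
with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
Let $\|f\|_\cL^2=\int f\cL f=\|\nabla f\|_{L^2}^2+m^{-2}\|\Delta f\|_{L^2}^2+L\bar f^2$. The Hardy and Poincar\'e inequalities, rescaled from the unit torus, give
\begin{equation}\label{hardy}
\big\|f/|x|\big\|_{L^2}+L^{-1}\|f\|_{L^2}\le C\|f\|_\cL .
\end{equation}
Put $g=\theta V$ and $\tilde g=v*(\theta q)$. Both belong to $H^2$, and $\cL(g-\tilde g)=[\cL,\theta]V$. Consider
\[
\mathcal K(f)=\int f\,[\cL,\theta]V=\mathcal K_1(f)+\mathcal K_2(f)+\mathcal K_3(f),
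\]
the three parts corresponding to the three terms of $\cL$.

For the Laplacian, $\mathcal K_1(f)=\int V(2\nabla\theta\cdot\nabla f+f\Delta\theta)$. By \eqref{theta} and \eqref{hardy},
\[
|\mathcal K_1(f)|\le C\delta\|g\|_{L^2}\|f\|_\cL,\qquad \mathcal K_1(g)=\int|\nabla\theta|^2V^2\ge0.
\]
For the bi-Laplacian,
\[
\mathcal K_2(f)=m^{-2}\int\Big(\Delta g\,\Delta f-\theta\Delta(\theta^{-1}g)\ \theta^{-1}\Delta(\theta f)\Big).
\]
We have $\|\theta^{\mp1}\Delta(\theta^{\pm1}f)-\Delta f\|_{L^2}\le C\|f\|_\cL$ and $\|\Delta f\|_{L^2}\le m\|f\|_\cL$. Hence $|\mathcal K_2(f)|\le C\eps\|g\|_\cL\|f\|_\cL$.

Finally $\mathcal K_3(f)=L^{-2}\int f(\bar g-\theta\bar V)$. Since $\theta\ge L^{-3/2}$, we have $|\bar V|\le\|g\|_{L^2}$. So for $L\ge L_0(\delta)$,
\[
|\mathcal K_3(f)|\le L^{-2}(1+\|\theta\|_{L^2})\|g\|_{L^2}\|f\|_{L^2}\le\delta^2L^{-1}\|g\|_{L^2}\|f\|_{L^2}.
\]

Taking $f=g-\tilde g$, and then $f=g$, we obtain
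\[
\|g-\tilde g\|_\cL\le C\delta\|g\|_{L^2}+C\eps\|g\|_\cL,\qquad \mathcal K(g)\ge-\delta^2\|g\|_{L^2}^2-C\eps\|g\|^2_\cL .
\]
In particular $\|g\|_\cL\le2\|\tilde g\|_\cL+C\delta\|g\|_{L^2}$. Since $\cL\tilde g=\eps\theta q$,
\[
\eps\int\theta^2V\ud q=\int g\,\cL\tilde g=\|\tilde g\|_\cL^2+\mathcal K(g)-\|g-\tilde g\|_\cL^2\ge(1-C\eps)\|\tilde g\|_\cL^2-C\delta^2\|g\|_{L^2}^2 .
\]
This is the claim, because $\|\tilde g\|_\cL^2=\eps\int\theta\ v*(\theta q)\ud q$.
\end{proof}

\subsection{Small scales: Energy against entropy}
We decompose the potential over balls, as in \cite{FL,HS}. Let $B_{y,t}$ be the ball of center $y$ and diameter $t$. Then
\[
\frac6{\pi t^3}\int\mathbf 1_{B_{y,t}}(x)\mathbf 1_{B_{y,t}}(x')\ud y=\chi\Big(\frac{|x-x'|}t\Big),\qquad \chi(s)=\Big(1-\frac32s+\frac12s^3\Big)\mathbf 1_{s\le1}.
\]
Two differentiations show that $e^{-r}=\frac13\int_0^\infty\chi(r/t)\,t(1+t)e^{-t}\ud t$. Since $(1-e^{-mr})/r=\int_0^me^{-sr}\ud s$, it follows that
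\[
\frac{1-e^{-mr}}{4\pi r}=\int_0^\infty\chi(r/t)\,\beta(mt)\frac{\ud t}{t^2},\qquad \beta(s)=\frac1{12\pi}\int_0^s\tau^2(1+\tau)e^{-\tau}\ud\tau .
\]
Note that $0\le\beta(s)\le C\min(1,s^3)$. Define
\[
v^s(x)=\eps\int_0^1\chi(|x|/t)\,\beta(mt)\frac{\ud t}{t^2}.
\]
This function is supported in $\{|x|\le1\}$. Both $v^s$ and $v-v^s$ have nonnegative Fourier coefficients; for $k=0$ we use $\hat v(0)=\eps L^2$. Moreover
\begin{equation}\label{vs}
0\le v^s\le Cb_1,\qquad 0\le v(0)-v^s(0)\le C\eps .
\end{equation}

For $Q$ as in \eqref{GNZ}, set
\[
I=\frac1\eps\int_\Lambda\theta^2\,\E_Q\Psi,\qquad \Sigma=\sum_{i\ne j}z_iz_j\theta_i\theta_j\,v^s(x_i-x_j).
\]
\begin{lemma}\label{short}
For every $K\ge1$, we have $-\E_Q\Sigma\le CI/K+C_{K,\delta}$.
\end{lemma}
\begin{proof}
For $B=B_{y,t}$ put $\theta_B=\sup_B\theta$, and let $R_B$ be the sum of Lemma \ref{expLLN} with $f=\theta/\theta_B$. Then
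\[
\Sigma=\frac6\pi\int_0^1\frac{\eps\beta(mt)}{t^5}\int_\Lambda\theta_B^2R_B\ud y\ud t .
\]
Choose $\lambda=K\min\big(1,(\eps/t)^{1/2},\eps t^{-3/2}\big)$, which satisfies the assumptions of Lemma \ref{expLLN}. The entropy inequality and Lemmas \ref{expLLN} and \ref{locent} give
\[
-\E_QR_B\le\frac{\mathrm{Ent}(Q_B|\mathsf P_B)+\log\E_{\mathsf P}e^{-\lambda R_B}}\lambda\le\frac1{\lambda\eps}\int_B\E_Q\Psi+C_K\frac{\lambda t^6}{\eps^2}.
\]
Integrating in $y$,
\[
-\E_Q\Sigma\le\frac{CI}K\int_0^1\frac{\eps\beta(mt)}{t^2}\Big(1+\sqrt{\frac t\eps}+\frac{t^{3/2}}\eps\Big)\ud t+C_K\int_0^1\frac{\lambda t}\eps\ud t\int_\Lambda\theta^2 .
\]
The first integral is bounded because $\beta(mt)\le C\min(1,t^3/\eps^3)$. In the second one, $\lambda t/\eps\le Kt^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{tilt}}\label{sec:tilt}
Let $Q$ be the probability measure proportional to $\exp(-\int U\ud\mu)\,\nu$. Put
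\[
q=\sum_jz_j\delta_{x_j}+\mu,\qquad V=v*q .
\]
Then \eqref{GNZ} holds with $h_a=-z_aV$. Since $\hat v\ge0$, we have $H\ge-CN$, so every expectation below is finite for fixed $\eps$ and $L$.

\smallskip
{\em Step I: The entropy identity.} Valences of both signs are present, and $h(e^h-1)\ge h_+^2$. Hence
\begin{equation}\label{coercive}
\eps^{-1}\E_Q\|\theta V\|_{L^2}^2\le CI .
\end{equation}
By neutrality $\sum_a\zeta_ah_a=0$, so that $\Psi=\sum_a\zeta_ah_ae^{h_a}$. Formula \eqref{GNZ} turns $I$ into an energy:
\begin{equation}\label{identity}
\begin{split}
I&=-\E_Q\sum_j\theta_j^2z_jV^{(j)}(x_j)\\
&=\E_Q\Big[-\int\theta^2V\ud q+v(0)\sum_j\theta_j^2z_j^2+\int\theta^2V\ud\mu\Big].
\end{split}
\end{equation}
Since $v-v^s$ and $v^s$ are of positive type,
\[
\int\theta\ v*(\theta q)\ud q\ge\Sigma+v^s(0)\sum_j\theta_j^2z_j^2+2\sum_jz_j\theta_j\,\big(v^s*(\theta\mu)\big)(x_j).
\]
Combine this with Lemma \ref{localize}, \eqref{vs} and \eqref{coercive}:
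\begin{equation}\label{Ibound}
\begin{split}
I\le{}& C\delta^2I+(-\E_Q\Sigma)_++C\eps\,\E_Q\sum_j\theta_j^2\\
&+2\Big|\E_Q\sum_jz_j\theta_j\big(v^s*(\theta\mu)\big)(x_j)\Big|+\E_Q\Big|\int\theta^2V\ud\mu\Big| .
\end{split}
\end{equation}
We now fix $\delta$ so that $C\delta^2\le1/2$. From here on the constants may depend on $p_0$.

\smallskip
{\em Step II: The linear terms.} Let $b=b_1+\eps\theta^2$, so that $b\le C\theta^2$ and $\int b\le C\eps$. We have $e^h\le h(e^h-1)/K+C_K$ for every real $h$. By \eqref{GNZ},
\begin{equation}\label{lin1}
\E_Q\sum_jb(x_j)\le CI/K+C_K .
\end{equation}
This controls the third term of \eqref{Ibound}, and the part of the fourth term due to $p\delta_0$.

The other part of the fourth term involves $f=\eps^{-1/2}\theta\ v^s*(\theta\kappa)$. By the Cauchy--Schwarz inequality, $|f|\le C\sqrt\eps\,\mathbf 1_{|x|\le2}$. Distinguishing whether or not $|h|\ge K\sqrt\eps$, we find
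\[
|e^h-1|\le\frac{h(e^h-1)}{K\sqrt\eps}+C_K\sqrt\eps .
\]
Using neutrality again,
\[
\Big|\E_Q\sum_jz_jf(x_j)\Big|=\frac1\eps\Big|\int f\,\E_Q\sum_a\zeta_az_a(e^{h_a}-1)\Big|\le CI/K+C_K .
\]

For the last term of \eqref{Ibound}, \eqref{meanvalue} with $\ell=1$ gives
\[
|V(0)|\le C\|\theta V\|_{L^2}+C\sum_jb(x_j)+C .
\]
Together with \eqref{coercive} and \eqref{lin1}, this yields
\begin{equation}\label{lin2}
\E_Q\int|V|\ud|\mu|\le C\sqrt I+CI/K+C_K .
\end{equation}

\smallskip
{\em Step III: Conclusion.} With Lemma \ref{short}, \eqref{Ibound} becomes
\[
I/2\le CI/K+C\sqrt I+C_K .
\]
Choosing $K$ large gives $I\le C$. For $\mu=0$, \eqref{coercive} and translation invariance show that $\E\,U(0)^2\le C\eps$. In general, Jensen's inequality and \eqref{lin2} give
\[
\log\E\,e^{-\int U\ud\mu}\le-\E_Q\int U\ud\mu\le\E_Q\int|V|\ud|\mu|+\int v*\mu\ud\mu\le C .
\]
The last integral is bounded by \eqref{vbound}. \qed

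\section{Cancellations under the Gibbs measure: Proof of Proposition \ref{fields}}\label{sec:fields}
Theorem \ref{pot} and the Cauchy--Schwarz inequality imply, for every $p$,
\begin{equation}\label{moments}
\E\big[U^2e^{p|U|}\big]\le C_p\,\eps,\qquad \E\big[|U|^3e^{p|U|}\big]=o(\eps).
\end{equation}
Hence $\eps n_a=\zeta_a\E e^{-z_aU}\to\zeta_a$. Averaging the equation $\cL U=\eps\sum_jz_j\delta_{x_j}$ gives
\[
L^{-2}\,\E U=\sum_a\zeta_az_a\E e^{-z_aU}=-\E U+O(\eps),
\]
so that $\E U=O(\eps)$.

\subsection{The correlation functions}
Define the covariance of the potential and its spectral measure by
\[
\Gamma(x)=\eps^{-1}\mathrm{Cov}\big(U(0),U(x)\big)=\int e^{ik\cdot x}\,\mathfrak m(\mathrm dk).
\]
Put $v^{\rm sc}=v-\eps\Gamma$ and $\bar v(x)=\eps+\eps/(|x|+\eps)$. Then $|\Gamma|\le C$ and $|v^{\rm sc}|\le C\bar v$.

\begin{lemma}\label{DH}
The measures $\mathfrak m$ converge narrowly to $\mathrm dk/\big((2\pi)^3|k|^2(1+|k|^2)\big)$, and $v^{\rm sc}(x)/\eps\to Y(x)$ for $x\ne0$. For each $n$, uniformly in the positions,
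\begin{equation}\label{expansion}
\varrho^{(n)}=\prod_{i\le n}n_{a_i}\ \Big[1-\sum_{i<j}z_iz_jv^{\rm sc}(x_i-x_j)+O\Big(\sum_{i<j}\bar v(x_i-x_j)^2\Big)+o(\eps)\Big].
\end{equation}
\end{lemma}
\begin{proof}
For $A=\sum_{i\le n}z_iU(x_i)$, \eqref{moments} gives $\log\E e^{-A}=-\E A+\frac12\mathrm{Var}A+o(\eps)$. Insert this in \eqref{corr}, both for $n$ points and for one point. Dividing, we obtain \eqref{expansion}.

By \eqref{GNZ}, \eqref{moments} and \eqref{neutral}, uniformly in $x$,
\begin{equation}\label{eqGamma}
\begin{split}
\cL\Gamma(x)&=\frac1\eps\sum_a\zeta_az_a\,\E\Big[e^{-z_aU(x)}\big(U(0)-\E U+z_av(x)\big)\Big]\\
&=-\Gamma(x)+(1+o(1))\frac{v(x)}\eps+o(1).
\end{split}
\end{equation}
In particular $|\cL\Gamma|\le C(1+1/|x|)$. Testing against the heat kernel at time $r^2\le1$ gives
\[
\int|k|^2e^{-r^2|k|^2}\mathfrak m(\mathrm dk)\le C/r .
\]
So $\mathfrak m(1/r\le|k|\le2/r)\le Cr$, and the measures $\mathfrak m$ are tight. Along a narrowly convergent sequence, $\Gamma$ converges locally uniformly. By \eqref{eqGamma}, the limit is a bounded solution of $-\Delta\Gamma+\Gamma=1/(4\pi|x|)$ in $\R^3$. The only such solution is $1/(4\pi|x|)-Y$, which proves the first two claims.
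\end{proof}

The explicit terms in \eqref{expansion} involve at most two ions. The cancellation rule therefore survives at the order that we need.

\subsection{Proof of i), ii) and iii)}
{\em Linear fields.} For i) it suffices to consider $X[g]$ and $X[g']$ with $g,g'\in\cD$. Their scalar product is a sum over $i$ and over $j,l\ne i$. The terms $j=l$ converge to $\sum_{a,b}\zeta_a\zeta_b\int g_{ab}\cdot g'_{ab}$. For $j\neq l$ we use \eqref{expansion} with $n=3$. The kernels have integral zero, so only the term $v^{\rm sc}(x_j-x_l)$ remains, and the limit is
\[
-\sum_{a,b,c}\zeta_a\zeta_b\zeta_cz_bz_c\iint g_{ab}(x)\cdot g'_{ac}(y)\,Y(x-y)\ud x\ud y .
\]
The sum of the two limits is $(g,g')$.

\smallskip
{\em The field $J[\gamma]$.} When the ions $i,j$ are inserted by \eqref{GNZ}, the exponential in \eqref{fluxes} cancels exactly. Since $\int\gamma_{ab}=0$, only the term of $X[g]_i$ which depends on $x_j$ contributes. By \eqref{dualg},
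\[
\la J[\gamma],X[g]\ra=\sum_{a,b}\zeta_a\zeta_b\int\gamma_{ab}\cdot g_{ab}=(g^\gamma,g),\qquad g\in\cD .
\]
In the same way, inserting two or three ions,
\[
\begin{split}
\|J[\gamma]\|^2={}&\sum_{a,b}\zeta_a\zeta_b\int|\gamma_{ab}(x)|^2\,e^{z_az_bv(x)}\,\E e^{z_aU(x)+z_bU(0)}\ud x\\
&+\sum_{a,b,c}\frac{\zeta_a\zeta_b\zeta_c}\eps\,\E e^{z_aU(0)}\iint\gamma_{ab}(x)\cdot\gamma_{ac}(y)\,e^{z_az_bv(x)+z_az_cv(y)+z_bz_cv(x-y)}\ud x\ud y .
\end{split}
\]
Expand the last exponential to first order. The quadratic remainder contributes $O(\eps)$, and only $v(x-y)$ survives the integration. Hence
\[
\|J[\gamma]\|^2\to\sum_{a,b,c}\zeta_a\zeta_b\zeta_c\int\overline{\hat\gamma_{ab}}\cdot\hat\gamma_{ac}\,\sC^{-1}_{bc}\frac{\ud k}{(2\pi)^3}=|g^\gamma|_\cH^2 .
\]
Thus $\|J[\gamma]-X[g]\|\to|g^\gamma-g|_\cH$ for all $g\in\cD$, and $J[\gamma]$ has the symbol $g^\gamma$.

\smallskip
{\em Fields of long range.} Let $\xi(k)$ be either $e$ or $\Pi(k)e$, and let $\mathcal T$ be the corresponding Fourier multiplier. For constants $\lambda_a$, we claim that
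\begin{equation}\label{longrange}
X_i=\lambda_{a_i}\big(\mathcal TU^{(i)}\big)(x_i)\qquad\text{has the symbol}\qquad \hat g_{ab}=\lambda_az_b\,\frac{\xi(k)}{|k|^2}.
\end{equation}
Take $\kappa\in C_c^\infty(\R^3;\R^3)$ with integral zero, and $g'_{ab}=\lambda_az_b\kappa$. Set $\Xi=\mathcal TU-(\cL\kappa)*U$. By \eqref{defv} and \eqref{GNZ},
\[
\|X-X[g']\|^2=\sum_a\frac{\zeta_a\lambda_a^2}\eps\,\E\big[e^{-z_aU(0)}|\Xi(0)|^2\big].
\]
The periodic Riesz transforms are bounded on $L^4(\Lambda)$, with a norm independent of $L$, and $\cL\kappa$ is bounded in $L^1$. By translation invariance,
\[
\E|\Xi|^4\le C\,\E U^4\le C\eps^{9/8}.
\]
Also $\E|e^{-z_aU}-1|^2\le C\eps$. We may therefore drop the exponential, with an error $O(\eps^{1/16})$. Lemma \ref{DH} and $\E U=O(\eps)$ now give
\[
\|X-X[g']\|^2\to\sum_a\zeta_a\lambda_a^2\int\frac{\big|\xi-|k|^2\hat\kappa\big|^2}{|k|^2(1+|k|^2)}\frac{\ud k}{(2\pi)^3}=|g-g'|_\cH^2 ,
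\]
because $\sum_{b,c}z_bz_c\sC_{bc}=|k|^2/(1+|k|^2)$. The right-hand side is arbitrarily small for a suitable $\kappa$. This proves \eqref{longrange}.

By Theorem \ref{pot}, the field $J^0-D\bz$ differs from $\big(D_{a_i}z_i^2e\,U^{(i)}(x_i)\big)_i$ by a field whose squared norm is $O(\eps^{1/8})$. With \eqref{longrange}, this completes the proof of ii).

The field $S^\circ\bz$ is of the form \eqref{longrange}, with $\xi=\Pi e$ and $\lambda_a=1/\eta$. The Fourier transform of its symbol is orthogonal to $k$, so the symbol belongs to $\cG^\perp$. Finally, by \eqref{GNZ}, Theorem \ref{pot} and Lemma \ref{DH},
\[
\begin{split}
\la\bz,S^\circ\bz\ra&=\sum_a\frac{\zeta_az_a}{\eta\eps}\,\E\big[e^{-z_aU}\,e\cdot\mathcal TU\big]=-\frac1{\eta\eps}\E\big[U\,e\cdot\mathcal TU\big]+o(1)\\
&\longrightarrow-\frac2{3\eta}\int\frac{\ud k}{(2\pi)^3|k|^2(1+|k|^2)}=-\frac1{6\pi\eta}.
\end{split}
\]
This proves iii).

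\subsection{Proof of iv)}
Let $g=\nabla\varphi$ and $X=X[g]$. For $R\ge1$, split
\[
S=\eps\,T+S^l,\qquad \hat S^l(k)=e^{-R^4|k|^4}\hat S(k).
\]
We also write $S^l$ for the matrix $(S^l(x_i-x_j))_{i,j}$, diagonal included. Then
\[
S^\circ X=r+S^lX-S^l(0)X,\qquad r_i=\eps^2\sum_{j\ne i}\sum_{l\ne j}T(x_i-x_j)\,g_{a_ja_l}(x_j-x_l).
\]
We have $S^l(0)=O(\eps)$. By \eqref{Mlower}, $0\le S^l\le M$, and hence $S^lM^{-1}S^l\le S^l$. It is therefore enough to prove that
\begin{equation}\label{twoclaims}
\|r\|\to0\quad\text{for each }R,\qquad\qquad \limsup\,\la X,S^lX\ra\le CR^{-3}.
\end{equation}

{\em The near part.} The multiplier
\[
\hat T(k)=\frac{|k|^2\mathrm{Id}-k\otimes k}{\eta\,(1+|k|^2/m^2)}\ \frac{1-e^{-R^4|k|^4}}{|k|^4}
\]
is a smooth symbol of order $-2$, uniformly in $m$. Hence $|T(x)|\le C_R|x|^{-1}(1+|x|)^{-10}$. Moreover $T*g_{ab}=0$, because $g_{ab}$ is a gradient, and $\int g_{ab}=0$. So the kernel of $r_i$ has integral zero in $x_j$ and also in $x_l$.

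Expand $\|r\|^2$ as a sum over $i,j,l,j',l'$. If $n$ of these ions are distinct, the prefactor is of order $\eps^{4-n}$.
\begin{itemize}
\item If $n=5$, each explicit term of \eqref{expansion} is independent of one of $x_j,x_l,x_{j'},x_{l'}$, and so gives zero. The remainder gives $o(1)$, since $\bar v^2\le C\eps^{3/2}(1+|x|^{-3/2})$.
\item If $n=4$, the constant term of \eqref{expansion} gives zero. Indeed, either one of $l,l'$ occurs only once, or $l=l'$ and we integrate in $x_j$. The other terms give $o(1)$, since $\bar v\le C\eps^{1/2}(1+|x|^{-1/2})$.
\item If $n\le3$, the contribution is $O(\eps)$, since $T$ is bounded in $L^1\cap L^2$.
\end{itemize}
This proves the first claim in \eqref{twoclaims}.

\smallskip
{\em The far part.} Since $g_{ba}(-x)=-g_{ab}(x)$, we have $\sum_iX_i\delta_{x_i}=\dv\Theta$, with the stress
\[
\Theta=-\frac\eps2\sum_{i\ne j}g_{a_ia_j}(x_i-x_j)\otimes(x_i-x_j)\int_0^1\delta_{x_j+s(x_i-x_j)}\ud s .
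\]
Let $\hat\kappa(k)=e^{-R^4|k|^4/2}$. By Parseval's identity and translation invariance,
\[
\la X,S^lX\ra\le\frac\eps\eta\,\mathrm{Var}\big(\kappa*\Theta(0)\big).
\]
Here $\kappa*\Theta(0)=\eps\sum_{i\ne j}f_{a_ia_j}(x_i,x_j)$, with
\[
|f_{ab}(x,y)|\le CR^{-3}(1+|x|/R)^{-10}\,\mathbf 1_{|x-y|\le C}.
\]
In $\eps\,\mathrm{Var}(\kappa*\Theta(0))$, identical pairs contribute $O(\eps)$, and pairs with one common ion contribute at most $CR^{-3}$. Disjoint pairs contribute
\[
\eps^3\int f\cdot f\ \big(\varrho^{(4)}-\varrho^{(2)}\otimes\varrho^{(2)}\big).
\]
By Lemma \ref{DH} and dominated convergence, the upper limit of this term is at most
\[
CR^{-6}\iint(1+|x|/R)^{-10}\,Y(x-x')\,(1+|x'|/R)^{-10}\ud x\ud x'\le CR^{-3}.
\]
This proves \eqref{twoclaims}, and Proposition \ref{fields}. \qed

\section{Appendix: Proof of Proposition \ref{limit}, and repulsive cores}
\subsection{Proof of Proposition \ref{limit}}
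The space $\cG$ consists of the $g\in\cH$ such that $\hat g=ik\,\Phi(k)$ with $\Phi(k)$ a Hermitian matrix. Indeed, this set is closed and contains the gradients of pair functions. Conversely, such a $\Phi$ can be truncated to an annulus and then approximated in $H^1$ by pair functions.

Suppose that $g$ is orthogonal to every $g^\gamma$, and use \eqref{dualg}. Taking for $\gamma_{ab}$ arbitrary curls shows that $\hat g=ik\Phi$ for some matrix $\Phi$. Taking $\gamma=\nabla\psi$ with $\psi_{ab}(x)=-\psi_{ba}(-x)$ shows that $\Phi$ is Hermitian. So $g\in\cG$, which proves the first claim.

Write $\Phi=B-iA$, with $B$ real symmetric and $A$ real antisymmetric. We have
\[
\sum_c\sC_{bc}z_c=\zeta_bz_b\,\frac{|k|^2}{1+|k|^2}.
\]
The integrand in \eqref{defR} is therefore
\[
\frac{2\,k\cdot e}{1+|k|^2}\sum_{a,b}\zeta_a\zeta_bD_az_a^2z_bA_{ab}-|k|^2\sum_a\zeta_aD_a\big(A\sC A^T+B\sC B^T\big)_{aa}.
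\]
We maximize for each $k$. The maximizer has $B=0$ and $A$ odd in $k$, so it defines a real kernel. This kernel belongs to $\cH$, being for each $k$ a projection of $\hat{\mathsf f}$. Rescaling $A$ and averaging $(k\cdot e)^2/|k|^2$ over directions gives \eqref{Rformula}.

For two species $A$ has a single entry $A_{12}=s$, and the expression in braces in \eqref{Rformula} is
\[
2s\,\zeta_1\zeta_2z_1z_2(D_1z_1-D_2z_2)-s^2\zeta_1\zeta_2(D_1+D_2)\frac{q^*+|k|^2}{1+|k|^2}.
\]
Using $\zeta_1z_1=-\zeta_2z_2$, its maximum is
\[
|z_1z_2|\,q^*\,\frac{1+|k|^2}{q^*+|k|^2}\ \sum_a\zeta_az_a^2D_a .
\]
Then \eqref{binary} follows from
\[
\int\frac{\ud k}{(2\pi)^3(1+|k|^2)(q^*+|k|^2)}=\frac1{4\pi(1+\sqrt{q^*})}.
\]

\subsection{The case $w_{ab}\neq0$}\label{sec:core}
Let the $w_{ab}$ be supported in $[0,r_0]$. Put $B_*=\{|x|\le r_0\eps\}$, let $N_*$ be the number of ions in $B_*$, and set
\[
W_a(x)=\sum_jw_{aa_j}(|x-x_j|/\eps).
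\]
Note that $0\le W_a(0)\le CN_*$ and $\mathbf 1_{B_*}\le Cb$.

\smallskip
{\em Proposition \ref{tilt}.} We include a further factor $e^{p'N_*}$ in the definition of $Q$, with $0\le p'\le p_0$. Then
\[
h_a=-z_aV-W_a+p'\mathbf 1_{B_*}.
\]
Lemmas \ref{expLLN} to \ref{short} hold for any $h_a$. So do \eqref{lin1} and the bound on $\E_Q\sum_jz_jf(x_j)$. Only \eqref{coercive} and \eqref{identity} have to be replaced. Set
\[
I'=I+\E_Q\sum_j\theta_j^2\,W^{(j)}_{a_j}(x_j)\ \ge I .
\]

First, $-\sum_a\zeta_ah_a\le\sum_a\zeta_aW_a$ and $\eps^{-1}\int\theta^2W_a\le C\eps^2\sum_j\theta_j^2$. In place of \eqref{identity}, formula \eqref{GNZ} gives
\[
I'\le-\E_Q\sum_j\theta_j^2z_jV^{(j)}(x_j)+C\,\E_Q\sum_jb(x_j),
\]
and the last term is controlled by \eqref{lin1}.

Second, choosing $a$ with $z_aV\le0$ gives $|z_aV|\le(h_a)_++W_a$. Hence $V^2\le C(\Psi+\sum_aW_a^2)$. Divide $\Lambda$ into cubes of side comparable to $\eps$, so small that any two ions in the same cube have repulsive energy at least $\frac12\min_{a,b}w_{ab}(0)$. If $N_\square$ is the number of ions in a cube,
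\[
\int\theta^2W_a^2\le C\eps^3\sum_\square\big(\sup_\square\theta^2\big)N_\square^2\le C\eps^3\sum_j\theta_j^2\big(1+W_{a_j}^{(j)}(x_j)\big).
\]
Together with \eqref{lin1}, this replaces \eqref{coercive} by
\[
\eps^{-1}\E_Q\|\theta V\|^2_{L^2}\le CI'+C_\delta,
\]
where $C$ depends neither on $\delta$ nor on $p_0$.

The three steps of subsection \ref{sec:tilt} now give $I'\le C$, and \eqref{lin1} gives $\E_QN_*\le C$. As before, we conclude that
\[
\E\exp\Big(p'N_*-\int U\ud\mu\Big)\le C(p_0),\qquad \E\,U(0)^2\le C\eps .
\]
The repulsion only adds factors smaller than one to \eqref{corr}, so the proof of Theorem \ref{pot} is unchanged.

\smallskip
{\em Proposition \ref{fields}.} Since $n_a\le C/\eps$, we have $\nu(W_a(x)\ne0)\le C\eps^2$. By H\"older's inequality,
\begin{equation}\label{rare}
\E\big[G\,\mathbf 1_{W_a(x)\ne0}\big]\le C\eps^{3/2}
\end{equation}
for any fixed product $G$ of factors $e^{p|U(y)|}$ and $e^{pW_b(y)}$, uniformly in the points. The formulas of Section \ref{sec:fields} change in two ways.

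Each $z_aU(x)$ in an exponent becomes $z_aU(x)+W_a(x)$. By \eqref{rare}, this changes by $o(\eps)$ the expectations which occur in the formula for $\E U$, in Lemma \ref{DH}, in $\|J[\gamma]\|^2$ and in the approximation of $J^0$. The bound $\E|e^{-z_aU-W_a}-1|^2\le C\eps$ still holds. In $\la\bz,S^\circ\bz\ra$, the Cauchy--Schwarz inequality bounds the change by $C\eps^{-1}\eps^{3/4}\eps^{1/2}\to0$.

The energy of each pair of inserted ions also gains the term $w_{ab}(|x|/\eps)\le C\bar v(x)^2$. It is absorbed in the quadratic remainders in \eqref{expansion} and in $\|J[\gamma]\|^2$.

Hence Proposition \ref{fields} holds as stated, and so does Theorem \ref{main}. \qed

\end{document}
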